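\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Singularities with bounded curvature]{Finite time singularities of line bundle mean curvature flow with bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jacob-Yau proved that the line bundle mean curvature flow can be continued while the derivative of the curvature is bounded. Han-Jin asked whether this bound follows from a $C^2$ bound for the potential. We show that it does not. In every complex dimension $n\geq 26$ we construct flows on flat tori which become singular in finite time, although the $C^2$-norm of the potential and the derivative of the phase stay bounded. Infinitely many blow-up rates occur. The same examples give compact graphical Lagrangian mean curvature flows which become singular with bounded slope and bounded mean curvature.
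\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be a holomorphic line bundle on a compact K\"ahler manifold $(X,\omega)$ of dimension $n$. If $F$ is the curvature of a Hermitian metric on $L$ and $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $(F_{j\bar k})$ with respect to $\omega$, the phase of the metric is
\[
\theta(F)=\sum_{j=1}^n\arctan\lambda_j .
\]

\begin{defn}
The metric is deformed Hermitian-Yang-Mills (dHYM) if $\theta(F)$ is a constant $\hat\theta$.
\end{defn}

This equation appeared in \cite{MMMS}, and Leung-Yau-Zaslow \cite{LYZ} identified it as the mirror of the special Lagrangian equation. Jacob-Yau \cite{JY} proposed to solve it by a flow.

\begin{defn}[Line bundle MCF]
The metrics $e^{-\varphi_t}h_0$, with curvatures $F_t$, move by the line bundle mean curvature flow if
\begin{equation}\label{flow}
\partial_t\varphi_t=\theta(F_t)-\hat\theta .
\end{equation}
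\end{defn}

\begin{thm}[\cite{JY}]\label{thm-JY}
Assume $\int_X(\omega-F)^n\neq0$. If $|\nabla F_t|$ is bounded on a finite interval $[0,T)$, then the flow extends past $T$.
\end{thm}

For hypercritical phase the operator $\theta$ is concave, and by the Evans-Krylov theory a bound for $|F_t|$ is enough. The convergence theorems of \cite{JY} and \cite{CJY} use this fact. Han-Jin replaced concavity by smallness.

\begin{thm}[\cite{HJ}]\label{thm-HJ}
If $h_0$ is dHYM and $\|D^2\varphi_0\|_{L^\infty}$ is small enough, then the flow exists for all time and converges exponentially.
\end{thm}

Their bound for $\nabla F_t$ is a Calabi type estimate which needs $D^2\varphi_t$ to be small. In \cite[Remark 5.1]{HJ} they state as an open problem whether a bound for $\|\varphi_t\|_{C^2}$ suffices. Chan-Jacob \cite{CJ} later found finite time singularities. Their mechanism drives an eigenvalue of $F_t$ to infinity, so it does not address this problem.

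On a flat torus, \eqref{flow} contains the potential equation of graphical Lagrangian mean curvature flow,
\begin{equation}\label{real}
u_t=\Theta(D^2u),\qquad \Theta(S)=\operatorname{tr}\arctan S .
\end{equation}
For \eqref{real}, Nguyen-Yuan \cite{NY} derived higher order estimates from a Hessian bound when $n\leq3$, and under additional conditions for larger $n$. On the other hand, singular stationary solutions were found recently.

\begin{thm}[\cite{BOS}]
The equation $\Theta(D^2u)=0$ has a solution in $C^{1,1}(\R^5)\setminus C^2(\R^5)$ which is homogeneous of degree two.
\end{thm}

This leaves open whether a smooth flow can run into such a cone while its Hessian stays bounded. We prove that this happens, so the answer to the problem of Han-Jin is negative.

\begin{thm}\label{main}
There are constants $\gamma\in(0,2)$ and $K$ with the following property. Let $\Lambda,\Lambda'\subset\R^{26}$ be lattices. Let $X$ be the product of the flat torus $\C^{26}/(\Lambda+i\Lambda')$ with any compact K\"ahler manifold, possibly a point, and let $(L,h_0)$ be trivial, so that $\hat\theta=0$. For every integer $\ell\geq2$ there is a smooth solution of \eqref{flow} on a finite interval $[0,T)$ such that
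\[
\sup_{t<T}\|\varphi_t\|_{C^2}\leq K,\qquad \sup_{X\times[0,T)}|d\theta(F_t)|<\infty,
\]
and
\[
\sup_X|\nabla F_t|=(T-t)^{-\frac{\ell}{2-\gamma}+o(1)}\qquad\text{as }t\to T .
\]
The initial potential can be taken arbitrarily small in $C^1$.
\end{thm}

Thus $\nabla F_t$ cannot be replaced by $F_t$ in Theorem \ref{thm-JY}, even if a dHYM metric exists. In Theorem \ref{thm-HJ}, smallness in $C^2$ cannot be replaced by smallness in $C^1$ together with a $C^2$ bound. Our flows come from solutions of \eqref{real}, and the graphs of their gradients give the following.

\begin{cor}
For every $n\geq26$ there is a mean curvature flow of compact Lagrangian graphs in a flat torus $T^{2n}$ which develops a finite time singularity, while the slope and the mean curvature stay bounded.
\end{cor}

Stolarski-Su \cite{SS1,SS2} constructed Lagrangian singularities with precise rates and with bounded mean curvature. Their tangent flow is a transverse pair of cones, whereas ours is a single Lipschitz graph. Silvestre \cite{Si} gave a numerically verified isolated singularity for some uniformly parabolic equation. Here the equation is prescribed.

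The singularity is modelled on a stationary cone and a smoothing of it, which we first have to construct. The symmetry of the cone is the octonionic version of the one in \cite{NTV,BOS}. The smoothing plays the role of the Hardt-Simon foliation \cite{HS}. We keep its Hessian bounded by four inequalities which are preserved along a continuity path. For the flow we follow the idea of Vel\'azquez \cite{Ve}: we select one eigenfunction on the cone and remove the more slowly decaying ones by a topological argument. This is done twice, first among symmetric flows on $\R^{26}$ and then on the torus, where the symmetry is lost. We do not claim that the dimension $26$ is optimal.

The paper is organized as follows. Section \ref{s2} reduces the stationary equation to two variables. Section \ref{s3} contains the differential inequalities and the Hessian estimate. The cone is constructed in Section \ref{s4} and smoothed in Section \ref{s5}. Theorem \ref{main} is proved in Section \ref{s6}, which uses Sections \ref{s3}--\ref{s5} only through Proposition \ref{model}.

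\section{Preliminaries}\label{s2}

\subsection{Uniformly parabolic equations}
Let $\cF$ be smooth and uniformly elliptic. We use the standard theory of viscosity solutions of $u_t=\cF(D^2u)$, see \cite{CC,IS}. In particular, the difference of two solutions satisfies the Pucci inequalities. So the comparison principle, the Krylov-Safonov estimates, the local maximum principle and, for stationary solutions, the boundary Harnack inequality apply to it. We need two further facts.
\begin{itemize}
\item[(R1)] The derivative $u_t$ satisfies an interior H\"older estimate \cite{CK}.
\item[(R2)] If a solution is sufficiently close in $C^0(B_1\times(-1,0])$ to a smooth solution, then it is smooth on $B_{1/2}\times(-\frac14,0]$ \cite{Sa,W}. The required closeness depends only on $\cF$ and on bounds for the smooth solution. By the Schauder estimates, each derivative of the difference is then bounded by a multiple of its $C^0$-norm.
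\end{itemize}

\subsection{The reduced equation}
Identify $\R^{26}$ with the traceless Hermitian $3\times3$ matrices over the octonions. The compact group $F_4$ acts orthogonally, and every matrix can be diagonalized. The roots $\alpha_1,\alpha_2,\alpha_3$ on the diagonal plane form a system $A_2$ with multiplicity $8$. If an invariant function restricts to $U$ on this plane, its Hessian has the eigenvalues of $D^2U$ and the eigenvalues $l_j=\alpha_j(DU)/\alpha_j(x)$, each of the latter $8$ times.

We shall vary the angle of the Weyl chamber. For $\tau=\tan^2\vt_0\in[\frac13,\frac34]$ put
\[
\kappa=1/\tau,\quad \alpha_{1}(z)=\tfrac12(z_1+\sqrt\kappa z_2),\quad \alpha_{2}(z)=\tfrac12(z_1-\sqrt\kappa z_2),\quad \alpha_3(z)=z_1 .
\]
The geometric value is $\tau=\frac13$. All potentials $U$ are odd in $x_2$, and we work on the sector $-\sqrt\tau x_1\leq x_2\leq0$. Its sides are the \emph{wall} $\alpha_1=0$ and the \emph{axis} $x_2=0$. With $z=x+iDU$ define
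\[
a=\arg\alpha_1(z),\quad b=-\arg\alpha_2(z),\quad c=-\arg\alpha_3(z),\quad h=a-b,\quad\psi=\Theta(D^2U).
\]
The reduced equation is
\begin{equation}\label{E}
E[U]:=\psi+8(h-c)=0 .
\end{equation}
Regularity at the wall means regularity of the function on $\R\times\R^9$ obtained by rotating about the wall. There \eqref{E} reads $\Theta(D^2U)=8(b+c)$, so the maximum principle and the Schauder theory apply. Norms are taken in the scale invariant sense, that is, for $U/r^2$ on the cylinder with coordinate $\log r$, where $r=|x|$. We fix a H\"older exponent $\alpha>\frac12$. By scale invariance, the derivatives of a $C^{2,\alpha}$ solution along $r\partial_r$ are again $C^{2,\alpha}$.

Let $\vt$ be the polar angle from the wall and $\delta=\vt_0-\vt$. Write
\[
M=-U_r/r=\tan\phi,\quad \nu=U_\vt/r^2,\quad D^2U=\begin{pmatrix}\lambda&\mu\\ \mu&\sigma\end{pmatrix},\quad\lambda=-\tan\bar\phi,
\]
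the Hessian being taken in the polar frame. Then
\[
(l_1,l_2,l_3)=(\tan a,-\tan b,-\tan c),\qquad l_j=-M+\nu C_j,
\]
where $(C_1,C_2,C_3)=(\cot\vt,-\cot(\vt+2\delta),\tan\delta)$. We also use
\[
\zeta=\sqrt\kappa z_2/z_1,\quad N=|\zeta|^2,\quad w=1-\zeta^2=de^{i\beta},\quad d_0=d\cos\beta .
\]
The triangle with vertices $-1,1,\zeta$ has the angles $B=a+c$ at $-1$ and $A=b-c$ at $1$, and $\beta=B-A=h+2c$.

Put $\rho=\alpha_1\alpha_2\alpha_3$ and $\cL=\Delta+8\nabla\log|\rho|\cdot\nabla$ on the graph of $DU$. By \eqref{E}, the mean curvature of the graph is the normal part of $8D\log|\rho|$. Hence $\cL$ is the linearization of $E$. For holomorphic $g$ and an orthonormal tangent frame $E_1,E_2$ we have
\begin{equation}\label{Lg}
\cL g=\partial^2g(E_1,E_1)+\partial^2g(E_2,E_2)+8\sum_j\partial_jg\,\overline{\partial_j\log\rho}.
\end{equation}

\begin{defn}
A $C^{2,\alpha}$ solution of \eqref{E} on $0<r<R$ is \emph{admissible} if $U=O(r^2)$, $U<0$ off the axis, and
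\begin{align*}
&\text{(A1)}\ \ \tfrac23c\leq h\leq c, &&\text{(A2)}\ \ \cos(a+b)\geq-\tfrac23,\\
&\text{(A3)}\ \ U_{x_1x_2}\geq0, &&\text{(A4)}\ \ e:=-M-\lambda\geq0 .
\end{align*}
\end{defn}

Let $U$ be admissible. The number $l_3$ is a weighted mean of $l_1$ and $l_2$, with the larger weight on $l_2$. So $\nu<0$ would give $c<0$ off the axis, since $h\geq0$. Thus $\nu\geq0$, and
\[
0\leq c\leq\phi\leq b\leq a<88^\circ,\qquad \phi\leq\bar\phi,\qquad 0\leq\psi\leq\tfrac83c .
\]
By (A2), $\zeta$ lies between $[-1,1]$ and the circular arc through $-1,i\sqrt5,1$. Hence $d\leq6$, $d_0\geq-\frac12$ and $\cos\beta\geq-\frac23$. Moreover
\begin{equation}\label{Z}
\theta_*:=\psi+\bar\phi=\arg\mathcal N<\frac\pi2,\qquad\text{where }\ \mathcal N=1+i\sigma+\frac{\mu^2}{1+i\lambda}.
\end{equation}
In particular $\psi\leq\frac4{11}\pi$.

On the wall we have $b=c=\phi$, $\mu=0$ and $\sigma=\tan a$. Near it, $\sigma=\nu_\vt-M$ and $l_1=\nu\cot\vt-M$, while $M$ and $\lambda$ vary by $O(\vt^2)$. Integrating \eqref{E} as an equation for $\nu$ to first order in $\vt$ gives $10a_\vt=8(b+c)_\vt$ on the wall. There $(b_\vt,c_\vt)=\cos^2\phi\,(\tan a+M)(\cot2\vt_0,-\tan\vt_0)$. So at wall points with $M>0$,
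\begin{equation}\label{wall}
9h=7c+\bar\phi,\qquad \frac{B_\vt}{A_\vt}=\frac{4-22\tau}{5+5\tau},\qquad (h-c)_\vt>0\ \text{ if }\tau>\tfrac13 .
\end{equation}

\section{Differential inequalities for admissible solutions}\label{s3}

In this section $U$ is admissible. We first treat (A1).

\begin{lem}\label{l-G}
Let $G$ be $h-\frac23c$ or $c-h$. Then $\cL G\leq C(G+|\nabla G|)$ locally away from the wall.
\end{lem}

\begin{proof}
For $k\in\{\frac23,1\}$ let $g=\log(\alpha_1\alpha_2\alpha_3^k)$, so that $\Im g=h-kc$. It suffices to find the sign of $\cL\Im g$ when $\Im g=0$ and $\nabla\Im g=0$. Indeed, we reach this case by changing the phase of $z$ and the tangent plane by $O(G+|\nabla G|)$, keeping $\zeta$ fixed.

Multiply $z$ by a constant so that $z_1=1$, and put $v=\partial g$, $k'=8-9k$. Then $\beta=(2+k)c$, $\partial\log\rho=v+(1-k)dz_1$, and
\[
v=w^{-1}(2+kw,-2\sqrt\kappa\zeta),\qquad -\partial^2g=\tfrac12(v-k\,dz_1)^2+2w^{-2}d\zeta^2+k\,dz_1^2 .
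\]
The tangent plane contains $\bar v$ and has the phase $\psi+2c=\beta+k'c$. So we can take $E_1=\bar v/|v|$ and $E_2=e^{i(\beta+k'c)}(-v_2,v_1)/|v|$, for which
\[
|v|\,d\zeta(E_1)=-\frac{(2\kappa-kN)\bar\zeta+(2+k)\zeta}{\bar w},\qquad |v|\,d\zeta(E_2)=(2+k)\sqrt\kappa\,e^{i(\beta+k'c)} .
\]
By \eqref{Lg}, the quantity $I=-\frac12|v|^2d^3\cL\Im g$ is
\begin{align*}
I={}&\sin\beta\,\big\{k'(|2+kw|^2+4\kappa N)+k(2+k)(2d_0+kd^2)-(2+k)^2+(2\kappa-kN)^2\big\}\\
&+\kappa(2+k)d\,\big\{(2+2k)\sin2k'c-kd\sin(2k'c+\beta)\big\}.
\end{align*}

\noindent\textbf{The case $k=1$.} Since $N^2=1-2d_0+d^2$,
\[
-I=\sin c\,\big[3\kappa d(8\cos c+d)-(4\cos^2c-1)(3d^2-12-8\kappa N+4\kappa^2)\big].
\]
We have $0<4\cos^2c-1\leq3\cos c$. If the last factor is negative, then $I\leq0$. Otherwise the bracket is at least
\[
3\cos c\,\big[8\kappa(d+N-1)+(3-\kappa)(4\kappa+4-d^2)\big].
\]
This is nonnegative, because $d+N-1\geq2(d-1)_+$ and $8(d-1)_++8\geq d^2$ for $d\leq6$. So $I\leq0$.

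\noindent\textbf{The case $k=\frac23$.} Put $p_j=\sin(j\beta/2)/\sin\beta$. Then
\[
I/\sin\beta\geq\tfrac89+\tfrac{80}9d_0+\tfrac{56}{27}d^2+8\kappa N+\tfrac{16}9\kappa d(5p_3-dp_5),
\]
and $p_3\geq\frac32\cos\beta$ in our range. If $\beta\geq\frac\pi2$, then $p_5\leq0$ and $N\geq1-d_0$, so the right side is at least $-\frac{32}9+\frac{16}3\kappa>0$. If $\beta\leq\frac\pi2$, then $p_5\leq\frac52\cos\beta$, and we get the lower bound
\[
\tfrac89+\tfrac{80}9d_0+\tfrac{56}{27}d^2+\kappa\big(8(d-1)_++\tfrac{40}9d_0(3-d)\big).
\]
It is affine in $d_0\in[0,d]$, and positive if $d\leq3$ or $d_0=0$. For $d_0=d\in[3,6]$ it is concave in $d$, with the value $\frac{1160}9-40\kappa>0$ at $d=6$. So $I\geq0$.
\end{proof}

\begin{lem}\label{l-twist}
At points off the wall where $\nu>0$, we have $U_{x_1x_2}>0$ and
\begin{equation}\label{tw}
\Im\big[e^{i\psi}\big(\alpha_1(z)^{-2}-\alpha_2(z)^{-2}\big)\big]<0 .
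\end{equation}
\end{lem}

\begin{proof}
Both $\alpha_1^{-2}$ and $-\alpha_2^{-2}$ lie in the lower half plane. Their sum is $-16\zeta/(z_1w)^2$, which has the argument $-(2c+2h+\upsilon)$, where $\upsilon=\pi-\arg\zeta\in(0,\frac\pi2]$. So $2c+2h+\upsilon<\pi$. Since $\psi\geq0$ and $2c+2h-\psi=10h-6c\geq0$, we get \eqref{tw}.

At a zero of $U_{12}$ its gradient vanishes too. There $D^2U$ and its first derivatives are diagonal, with $U_{112}=U_{122}=0$. Applying $\partial_1\partial_2$ to \eqref{E} gives
\[
\sum_j\frac{U_{12jj}}{1+U_{jj}^2}=2\sqrt\kappa\,\Im\big[(1+iU_{11})(1+iU_{22})(\alpha_1^{-2}-\alpha_2^{-2})\big]<0,
\]
which is impossible at a minimum.
\end{proof}

For (A4) we need an algebraic inequality. Put $H_j=C_j/(1+l_j^2)$ and $H=\sum H_j$.

\begin{lem}\label{l-H}
We have $H\geq H_3=\cos^2c\tan\delta$ and $\sum l_jH_j^2\geq-H^2\tan c$.
\end{lem}

\begin{proof}
Since $a\geq b$ and $H_2\leq0$, it suffices to prove $H_1+H_2\geq0$. This is clear if $a+b=0$. In general $H_1+H_2$ is the real part of the derivative of $\log(\alpha_1\alpha_2)$ at $z$ in the direction $(-x_2,x_1)$. Normalize $z_1=1-il$ and $\sqrt\kappa z_2=-\xi+iy$, where $l=\tan c$. Then $H_1+H_2$ has the sign of $(1+\tau)\xi\cos h-(y+\tau\xi l)\sin h$. With $k=-\cos(a+b)\leq\frac23$,
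\[
\xi\sin(a+b)=\sin h+l(\cos h-k),\qquad y\sin(a+b)=\cos h+k-l\sin h .
\]
So we have to show
\[
l(1-k\cos h)-k\sin h+\tau(\cos h-l\sin h)\big(\sin h+l(\cos h-k)\big)\geq0 .
\]
We may assume $h>0$. From $h\leq c$ and $h+2c<\frac{3\pi}4$ we get $h<\frac\pi4$ and $\tan h\leq l\leq\cot h$. The left side increases in $\tau$, decreases in $k$ and is concave in $l$. So we take $\tau=\frac13$, $k=\frac23$ and check the endpoints. Put $s=\cos h$. At $l=\cot h$ the value is $(s-\frac23)/\sin h>0$. At $l=\tan h$ it is $\tan h/(9s)$ times
\[
12s^3-16s^2+3s+2=(s-\tfrac34)^2(12s+2)+\tfrac78-\tfrac34s>0 .\qedhere
\]
\end{proof}

\begin{lem}\label{l-e}
Locally, and also at the wall, $\cL(r^2e)\leq C(e+|\nabla e|)$.
\end{lem}

\begin{proof}
Regard $E$ as a function of $\mathbf j=(\lambda,\mu,\sigma,l_1,l_2,l_3)$, and denote $r\partial_r$ by a dot. With $v=U/r^2$ we have $e=-\ddot v-2\dot v$. Differentiating \eqref{E} gives $E'(\dot{\mathbf j})=0$ and $\cL(r^2e)=E''(\dot{\mathbf j},\dot{\mathbf j})$. Moreover
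\[
\dot M=e,\qquad\dot\lambda=-e-\dot e,\qquad\dot\nu=\mu-\nu,\qquad\dot\mu=-(\mu-\nu)-e_\vt .
\]
So up to $O(e+|\nabla e|)$, the bounded vector $\dot{\mathbf j}$ is a multiple of the vector $\mathbf v=(0,-1,*,C_1,C_2,C_3)$ with $E'(\mathbf v)=0$. Put $Y=\Re\mathcal N=1+\mu^2\cos^2\bar\phi$. Along $\mathbf v$ the derivative of $\log\mathcal N$ is
\[
-2\mu Y^{-1}\cos^2\bar\phi-8H\tan\theta_*-8iH .
\]
Therefore
\[
-E''(\mathbf v,\mathbf v)=\frac{2\cos\bar\phi\sin\psi}{|\mathcal N|}+16\Big(\sum l_jH_j^2+8H^2\tan\theta_*+\frac{2H\mu\cos^2\bar\phi}Y\Big).
\]
By Lemma \ref{l-H}, it remains to prove
\begin{equation}\label{goal}
7H\tan\theta_*\geq-2\mu Y^{-1}\cos^2\bar\phi .
\end{equation}
Condition (A3) says $-2\mu\leq(\sigma-\lambda)\tan2\delta$, and \eqref{Z} gives $\sigma-\lambda\leq2Y\tan\theta_*$. So the right side of \eqref{goal} is at most $2\cos^2c\tan2\delta\tan\theta_*$. It is also at most $\cos\bar\phi$.

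If $\delta\leq\frac\pi6$, then $\tan2\delta\leq3\tan\delta$, and the first bound gives \eqref{goal}. If $\delta>\frac\pi6$ and $\bar\phi\geq\frac\pi{12}$, the second bound does, since $7\tan\delta\sin\bar\phi>1$. In the remaining case $|C_2|\leq C_3$. Hence $|H_2|\leq H_3$, $\tan b\leq2M$ and $a\leq b+c<\frac\pi4$. So $H\geq H_1\geq\frac12\cot\vt\geq\tan2\delta$, and the first bound applies again.
\end{proof}

We say that an odd function is \emph{strictly positive} if it is positive off the axis and has nonzero normal derivative on the axis.

\begin{lem}\label{l-strict}
We have $U_{x_1x_2}>0$, and $h-\frac23c$ is strictly positive. So is $c-h$, if $\tau>\frac13$ or $e\equiv0$. So is $e$, unless $e\equiv0$.
\end{lem}

\begin{proof}
$M$ is nondecreasing in $r$ and $U<0$, so $M>0$ on the wall. By \eqref{wall}, there $h\geq\frac89c>0$, and $h<c$ in the two stated cases. Also $U_{x_1x_2}=\frac12(\sigma-\lambda)\sin2\vt_0>0$ on the wall. Now apply the strong maximum principle and the Hopf lemma, using Lemmas \ref{l-G} and \ref{l-e}. Finally, $\nu>0$ in the interior since $h>0$, and on the axis by the Hopf lemma for $U$. So Lemma \ref{l-twist} applies.
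\end{proof}

The last lemma of this section is the Hessian estimate. We use rotations as in \cite{Y} and a computation of constant rank type \cite{CF}.

\begin{lem}\label{l-C2}
Admissible solutions on $r<1$ are bounded in $C^{2,\alpha}$ on $r\leq\frac34$, uniformly in $\tau$.
\end{lem}

\begin{proof}
We first note that a potential with bounded Hessian and Lipschitz phase has an interior $C^{2,\alpha}$ estimate, if it depends on two variables or is $O(9)$-invariant on $\R\times\R^9$ (compare \cite{NV}). By the usual blow-up argument, it suffices that entire solutions with constant phase and bounded Hessian are quadratic. In two variables this follows from Nirenberg's estimate. For an invariant solution $\bar U(s,y)$, the function $q=\bar U_y/y$ satisfies
\[
g^{ij}q_{ij}+\big(2g^{yy}+8(1+q^2)^{-1}\big)q_y/y=-2g^{sy}q_s/y=O(q_s^2),
\]
where $g$ is the induced metric. The weak Harnack inequality in $\R^{10}$ for $e^{\pm Cq}$ shows that $q$ is constant. So $\bar U$ is quadratic.

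We rescale so that we work near $r=1$.

\noindent\textbf{Estimate near the wall.} Since $\lambda\leq0\leq\sigma$,
\[
(1-\lambda)(1+\sigma)+\mu^2\geq|\det(I+iD^2U)| .
\]
Rotate the complex coordinate along the wall by $e^{i\pi/4}$ and the normal ones by $e^{-i\pi/4}$. In a uniform neighborhood of the wall, the gradient graph in $\C^{10}$ then becomes a graph with uniformly bounded slope. So its tangent planes are uniformly H\"older continuous. On the wall their angles $a$ and $\psi-a$ lie in $[-88^\circ,88^\circ]$. This bounds $D^2U$ near the wall.

\noindent\textbf{Estimate away from the wall.} Make the two rotations in the directions $(1,-1)$ and $(1,1)$ instead. The slope is again bounded, since
\[
1-\det D^2U+2U_{x_1x_2}\geq\cos\psi\,|\det(I+iD^2U)| .
\]
If the lemma fails, we thus obtain a smooth limit surface and a point on it, with $r=1$, where the tangent plane has the angles $\frac\pi2$ and $\psi-\frac\pi2$.

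Suppose $\psi=0$ there. Then $y=\Im z$ is a local coordinate, and the Legendre transform $U^*(y)$ satisfies $\Theta(D^2U^*)=8\arg\rho$. Since $y_2\geq0$ nearby, we have $y_2>0$ and hence $\nu>0$. By (A3), $U^*_{12}\geq0$, and $D^2U^*=0$ at the point. As in Lemma \ref{l-twist} we find $\Delta U^*_{12}=2\sqrt\kappa\Im(\alpha_1^{-2}-\alpha_2^{-2})<0$, a contradiction.

Suppose $\psi>0$. Then the point is off the axis, so $H>0$. Since $\lambda\leq0$, the vertical direction is the angular one. Hence $r$ and $p=U_\vt$ are local coordinates. The function $Z=p\vt-U$ has $Z_p=\vt$ and $Z_r=rM$. Condition (A4) and the definition of $\psi$ become
\begin{gather*}
\begin{pmatrix}Z_{rr}-M&Z_{rp}\\ Z_{rp}&Z_{pp}\end{pmatrix}\geq0,\\
Z_{rr}+2r\nu Z_{rp}+r^2(1+\nu^2)Z_{pp}-r^2M\det D^2Z=\cot\psi\,(1-r^2MZ_{pp}-r^2\det D^2Z).
\end{gather*}
At the point, $Z_{pp}$, $Z_{rp}$ and $DZ_{pp}$ vanish, and $Z_{rr}=\cot\psi$. By \eqref{E}, $\psi_p=-8H$ and $\psi_{pp}=16\sum l_jH_j^2$ there. Differentiating in $p$, we get $Z_{rrp}=(\cot\psi)_p>0$ and
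\[
Z_{pprr}+2\nu Z_{pppr}+(\nu^2+\csc^2\psi)Z_{pppp}=(\cot\psi)_{pp}.
\]
The matrix inequality now forces $\cot\psi>M$ and $D^2Z_{pp}\geq2Z_{rrp}^2\,dr^2/(\cot\psi-M)$. Together these give $\sum l_jH_j^2+8H^2\tan(\psi+\phi)\leq0$, contrary to Lemma \ref{l-H}.
\end{proof}

\section{Existence of the cone}\label{s4}

Let $L_0$ be the linearization of $E$ at $0$. Let $U_0$ be its homogeneous solution of positive degree $\gamma_0=\gamma_0(\tau)$ which is negative off the axis.

\begin{lem}\label{l-lin}
We have $\gamma_0(\frac13)=3$ and $\gamma_0(\frac34)<2$. If $\tau>\frac13$ and $\gamma_0\geq2$, then $U_0$ satisfies the linearized inequalities \textup{(A1)} and \textup{(A3)} strictly.
\end{lem}

\begin{proof}
The cubic $P=x_2(x_1^2-\frac{\kappa-2}3x_2^2)$ is negative off the axis, and $L_0P=18(3-\kappa)x_2$. So $\gamma_0(\frac13)=3$, and $\gamma_0<3$ for $\tau>\frac13$.

Let $2\leq\gamma_0<3$. Write $U_0=-x_1^{\gamma_0}f(\xi)$ with $\xi=-\sqrt\kappa x_2/x_1\in[0,1]$. At $x_1=1$ the linearized angles and the equation are
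\[
c=\gamma_0f-\xi f',\quad h=\frac{2(\kappa\xi f'-c)}{1-\xi^2},\quad(\kappa+\xi^2)c'=(\gamma_0-1)(\xi c+\kappa f')+8\xi(c-h).
\]
For $k\in\{\frac23,1\}$ put $s=\xi^2$ and $p=(2+k-ks)/2\kappa$. Then $g=\xi f'-pc$ has the sign of $h-kc$. It satisfies $g'=q_1g+q_2R(s)$, where $q_1,q_2$ are continuous on $(0,1)$, $q_2>0$, and
\[
R(s)=(\gamma_0p+ks/\kappa)(\kappa+s)-(1+p)\big[(\gamma_0-1)(s+\kappa p)+8(1-k)s\big].
\]
Both $g'(0)$ and $R(0)$ have the sign of $1-(\gamma_0-1)p(0)$. If they vanish, $q_1$ is bounded near $0$. The quadratic $R$ has $R(1)=(1+\tau)(9k-6-\gamma_0)$ and the leading coefficient $\frac k{2\kappa}\big(9-8k-\frac k2(\gamma_0-1)\big)$. It follows that $R(s)/((1-s)R(1))$ is strictly increasing. At the wall $9h=(6+\gamma_0)c$, so $gR(1)<0$ near $\xi=1$.

If $R(0)R(1)\geq0$, the equation for $g$ would give $gR(1)>0$ on $(0,1)$. So $g'(0)R(1)<0$. If $g$ had a first zero in $(0,1)$, then $R(s)R(1)>0$ beyond it, and again $gR(1)>0$ near $\xi=1$. This proves that (A1) is strict. Then $c'>0$, which is (A3). Finally, $g'(0)>0$ for $k=\frac23$ means $\gamma_0<1+\frac34\kappa$, which excludes $\tau=\frac34$.
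\end{proof}

A \emph{cone} is a solution of \eqref{E} which is homogeneous of degree two. As $\vt$ increases, $\zeta=i\sqrt Ne^{i\chi}$ traces a curve starting at $-1$, which we call the \emph{arch}. The phase of the tangent plane and the Legendrian condition give its direction $\Psi$ and the arclength derivatives:
\begin{equation}\label{arch}
\begin{gathered}
\Psi=\psi+2c=26c-8\beta,\qquad c'=\frac{\Im(\bar\zeta e^{i\Psi})}{\kappa+N}=\frac{N\chi'}{\kappa+N},\\
\chi'=-\cos(\Psi-\chi)/\sqrt N,\qquad N'=2\sqrt N\sin(\Psi-\chi).
\end{gathered}
\end{equation}
For an admissible cone, $c'<0$ by Lemma \ref{l-strict}. Also $A$ increases, because $\Psi+A=\psi+b+c\in(0,\pi)$. So the arch is a graph $B=\Gamma(A)$, ending where $A=B$.

\begin{lem}\label{l-cone}
If $V$ is an admissible cone, then $\tau<\frac34$ and \textup{(A2)} is strict. Moreover $E[kV]\geq c_0k(1-k)\delta$ for $0\leq k\leq1$, with some $c_0>0$.
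\end{lem}

\begin{proof}
At the axis, \eqref{arch} gives $h/c\to(2\kappa-2)/(1+N)$. By Lemma \ref{l-strict} this exceeds $\frac23$. So $N<3\kappa-4\leq5$. Hence $\tau<\frac34$, and (A2) is strict on the axis.

Put $G=9h-8c=\beta-\Psi$. It vanishes at both ends of the arch, and $(a+b)'$ has the sign of $-G$. At a zero of $G$ off the wall, \eqref{arch} shows that $G'$ has the sign of $4N-9\kappa+13$. Suppose equality holds in (A2) at some point. Then $G=0$ and $4N-9\kappa+13\geq0$ there; on the wall this follows from \eqref{wall}. At this point $\sin(\beta-\chi)=\frac23\sin\chi>\sin\frac{4\chi}9$. Thus $2c=\frac9{13}\beta>\chi$.

We claim that $2c>\chi$ until the axis is reached. The function
\[
r^{-2}(x_1|V_1|-|x_2|V_2)=M\cos2\delta-\nu\sin2\delta
\]
vanishes on the axis and has the $\delta$-derivative $(\sigma+\lambda)\sin2\delta>0$. So it is positive. At a point with $2c=\chi$ this means $|z_2|<|z_1|$, that is, $N<\kappa$. Then $(2c-\chi)'>0$, which proves the claim.

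Hence $\Psi>\chi$ and $N$ increases, so $G'>0$ at all later zeros of $G$. Just after our point, $G$ cannot be negative, because $a+b$ is maximal. So $G$ is positive and never returns to zero, a contradiction.

The function $f(\theta)=\arctan(k\tan\theta)$ is convex on $[0,\frac\pi2)$. The angles of $D^2V$ are $-\theta_1$ and $\theta_1+\psi$ with $\theta_1\geq c$. Hence
\[
E[kV]\geq\psi f'(c)+8hf'(b)-8f(c)=8h\big(f'(b)-f'(c)\big)+8\big(cf'(c)-f(c)\big).
\]
The first term gives the required bound near the axis, and the second gives it elsewhere.
\end{proof}

Letting $k\to0$ shows that $\gamma_0(\tau)>2$ whenever an admissible cone exists. Letting $k\to1$ shows that $-V$ is a strict subsolution of $\cL$. So $\cL$ at $V$ has a strictly positive homogeneous solution $J$ of degree $\gamma\in(0,2)$.

\begin{lem}\label{l-path}
For every small $s_0>0$ there is a compact connected family of admissible cones which contains a cone with $\tau=\frac13$ and a cone with $\phi=s_0$ on the wall.
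\end{lem}

\begin{proof}
We argue as in global bifurcation theory \cite{R}. Cones solve an ordinary differential equation with a regular singular point at the wall. For given $(s,\tau)$ it has a unique regular solution with $\phi=s$ there. Let $S(s,\tau)$ be the value of $M/s$ on the axis, where this is defined. It extends continuously to $s=0$, and has the sign of $\gamma_0-2$ there when $\gamma_0$ is near $2$.

Let $\mathcal Z$ consist of the admissible cones and the points $(0,\tau)$ with $\gamma_0(\tau)=2$. By Lemmas \ref{l-C2} and \ref{l-cone} it is compact and avoids $\tau=\frac34$. By Lemmas \ref{l-strict}, \ref{l-lin} and \ref{l-cone} it is open in $\{S=0\}$ where $\tau>\frac13$. Suppose no component of $\mathcal Z$ joins $s=0$ to $\tau=\frac13$. Then $\mathcal Z\cap\{s=0\}$ has a relatively compact neighborhood in $\{s\geq0,\ \frac13<\tau<\frac34\}$, in which all zeros of $S$ belong to $\mathcal Z$, and with no zeros on its relative boundary. The degree of $S(s,\cdot)$ on its slices is independent of $s$. But it is $-1$ for $s=0$ by Lemma \ref{l-lin}, and $0$ for large $s$.

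So such a component exists. In its part $s\geq s_0$, take the component of a point with $\tau=\frac13$. It reaches $s=s_0$.
\end{proof}

\section{Smoothing of the cone}\label{s5}

\begin{prop}\label{model}
There are odd $F_4$-invariant functions $V,W,J$ on $\R^{26}$ such that:
\begin{enumerate}
\item $V$ is homogeneous of degree two, smooth off the origin, and $\Theta(D^2V)=0$. The set $\Omega=\{V>0\}$ is the cone over a smooth connected domain, and $DV\neq0$ on $\partial\Omega\setminus\{0\}$.
\item $J$ solves the linearized equation at $V$, is homogeneous of degree $\gamma\in(0,2)$, and is positive in $\Omega$.
\item $W$ is smooth, $D^2W$ is bounded, $\Theta(D^2W)=0$, and $0<W<V$ in $\Omega$. There $W_\eps=\eps^2W(\cdot/\eps)$ decreases from $W_0=V$ to $W_\infty=0$.
\end{enumerate}
\end{prop}

\begin{proof}
We choose small numbers $s_0,\eps,\eps'$, in this order. For $V$ in the family of Lemma \ref{l-path}, consider the problem
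\begin{equation}\label{DP}
E[U]=0\ \text{ for }r<1,\qquad U=V+\eps J\ \text{ for }r=1,
\end{equation}
where $U/r^2\to0$ in $C^{2,\alpha}$ at the origin. A solution is unique, and $V<U<0$ off the axis. By Lemma \ref{l-cone}, $E[kr^\eta V]\geq0$ on $r\leq1$ if $\eta$ is small in terms of $1-k$. So for $0<k<1$,
\begin{equation}\label{bar}
U\geq kV\ \text{ for }r=R\quad\Longrightarrow\quad U\geq k(r/R)^\eta V\ \text{ for }r\leq R .
\end{equation}

Let $B=\tilde\Gamma(A)$ be the solution of \eqref{arch} with the parameter $\tau'=\tau+\eps'$ and the same initial angle as the arch of $V$. We call $V$ \emph{good} if \eqref{DP} has an admissible solution with
\[
B\leq\tilde\Gamma(A),\qquad\|U-V\|_{C^{2,\alpha}(r\geq1/2)}\leq1 .
\]
By Lemma \ref{l-cone}, the first condition makes (A2) strict. By Lemma \ref{l-C2} and \eqref{bar}, the set of good cones is closed.

\noindent\textbf{Step 1: The outer boundary.} For good $V$, the function $(U-V)/\eps$ is bounded and solves a linear equation with uniformly H\"older coefficients. So it converges to $J$ as $\eps\to0$, uniformly in $V$. The convergence is in $C^2$ away from the origin, with $C^{2,\alpha}$ bounds, and it is smooth away from the wall. Hence the norm condition is strict. On $r=1$, (A1) and (A3) are strict, and so is (A4), since $e/\eps\to\gamma(2-\gamma)J$.

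Write $J=|z|^\gamma f$, where $f$ is a function of the arclength on the link, measured from the wall. Then $(|\rho|^8f')'=-\gamma(\gamma+24)|\rho|^8f$. So $f'<0$ off the wall, and $f''<0$ on it. The normal variation of the graph is $i\nabla J$, and $d\zeta(iz)=0$. Hence $\zeta$ moves to the right of the arch, at a rate comparable to $|f'|$ and thus to $|1+\zeta|$. Therefore $B\leq\Gamma(A)-c_1\eps$ on $r=1$, with $c_1>0$. The same holds on the axis by \eqref{bar}. For small $\eps'$ we conclude that $B<\tilde\Gamma(A)$ on $r=1$, on the axis and near the origin.

\noindent\textbf{Step 2: Openness for $\tau>\frac13$.} The equality $B=\tilde\Gamma(A)$ cannot hold on the wall, because the slope in \eqref{wall} decreases strictly in $\tau$. Suppose it holds at an interior point, where $\tilde\Gamma$ has the direction $\Psi$. There $d\zeta$ has real rank one on the tangent plane. So this plane is spanned by a vector in $\C z$, on which $d\zeta$ and $\partial^2\zeta$ vanish, and a unit vector $E_1$ Hermitian orthogonal to $z$. With $z_1=1$ we have
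\begin{gather*}
d\zeta(E_1)=\sqrt{\kappa+N}e^{i\Psi},\qquad\partial^2\zeta(E_1,E_1)=2\bar\zeta e^{2i\Psi},\\
\sum\partial_j\zeta\,\overline{\partial_j\log\rho}=-2(\kappa+N)\bar\zeta/\bar w-3\zeta .
\end{gather*}
Let $D_\Gamma$ be the signed distance from $\zeta$ to $\tilde\Gamma$, positive on the left. By \eqref{Lg} and \eqref{arch},
\[
\cL D_\Gamma=26(\kappa+N)\Im(\bar\zeta e^{i\Psi})\Big(\frac1{\kappa+N}-\frac1{1/\tau'+N}\Big)>0 .
\]
This is impossible at a maximum. So $B<\tilde\Gamma(A)$ everywhere. The other inequalities are strict by Lemma \ref{l-strict}.

The linearization of \eqref{DP} has no term of order zero, and it tends to $L_0$ at the origin. Since $\gamma_0>2$, it is invertible. So \eqref{DP} is solvable for nearby cones, and the strict inequalities persist away from the origin.

Near the origin we use the following fact. Consider negative solutions, tending to zero at the origin, of linear equations without term of order zero which converge to $L_0$ on expanding sectors. After normalization they converge to a multiple of $U_0$. This follows from the maximum principle, the boundary Harnack inequality and separation of variables. Applied to rescalings of $U$, it gives (A1) and (A3) by Lemma \ref{l-lin}, and (A4) because $\gamma_0>2$. So the nearby cones are good.

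\noindent\textbf{Step 3: The small cone is good.} Let $V$ have $\phi=s_0$ on the wall. Multiplying the boundary data by a parameter in $[0,1]$, and using \eqref{bar} and the Schauder estimates, we solve \eqref{DP} with $\|U\|_{C^{2,\alpha}}\leq Cs_0$. Step 1 applies to this solution. The function $rU_r-2U$ is annihilated by $\cL$ and is negative on $r=1$. So it is negative, and its radial derivative is $-re$. Apply the fact from Step 2 to $U$ and to $rU_r-2U$. If $s_0$ and $r_0$ are small, independently of $\eps$, we get (A1), (A3) and (A4) on $r\leq r_0$. On $r\geq r_0$ they follow from Step 1.

Let $\tilde\Gamma_s$ be the solution of \eqref{arch} with the parameter $\tau'$ and $c=s$ at the wall. As $s\to0$, the curves $s^{-1}\tilde\Gamma_s$ converge smoothly to a curve on which $A/B=\sin\vt/\sin(\vt+2\delta)$. This curve is transverse to the rays, so the $\tilde\Gamma_s$ are nested for small $s$. Take the least $s\geq s_0$ such that $B\leq\tilde\Gamma_s(A)$ for $U$. Steps 1 and 2 exclude a contact, so $s=s_0$.

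\noindent\textbf{Step 4: The limit.} By connectedness, some cone with $\tau=\frac13$ is good. Let $\eps\to0$ along a sequence for which these cones converge, and call the limit $V$. Choose $r_\eps$ with $\max_{r=r_\eps}U/V=\frac12$. Then $r_\eps\to0$. By Lemma \ref{l-C2}, the rescalings $r_\eps^{-2}U(r_\eps x)$ subconverge to a nonzero solution $W$ on the whole sector, with bounded Hessian and $V\leq W\leq0$. By \eqref{bar}, $W=O(r^{2+\eta})$ at the origin.

By (A4), $W/r^2$ is nonincreasing in $r$, so $W$ has a nonzero blow-down. If it were different from $V$, it would be at least $kV$ for some $k<1$ by the Hopf lemma. Then \eqref{bar} would force it to vanish. So the blow-down is $V$.

Extend $V$, $W$ and $-J$ invariantly to $\R^{26}$. They are odd, because $-1$ acts on the chamber as the reflection in the axis. The normal slice at a wall orbit is $\R\times\R^9$, so they are $C^{2,\alpha}$ there. The Hessian of $W$ is also H\"older continuous at the origin. Elliptic regularity and the strong maximum principle give the remaining statements.
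\end{proof}

\section{Finite time singularities of the line bundle MCF}\label{s6}

From now on $V,W,J,\Omega,\gamma$ are as in Proposition \ref{model}, and the other letters of Sections \ref{s3}--\ref{s5} are free again. Fix a radial cutoff function $\chi$, equal to $1$ on $B_1$ and supported in $B_2$. Put
\[
K_0=\sup\|D^2W\|+\sup\|D^2(\chi V)\|+3,\qquad\varrho=(|x|^2+|t|)^{1/2}.
\]
Choose a smooth odd function $f$, equal to $\arctan$ on $[-K_0,K_0]$, with $f'$ between two positive constants. We study
\begin{equation}\label{mod}
u_t=\cF(D^2u),\qquad\cF(S)=\operatorname{tr}f(S),
\end{equation}
and show at the end that $\|D^2u\|\leq K_0$. The singular time will be $0$.

\subsection{Solutions with prescribed decay}
The graph of $DV$ is a minimal cone, and the linearization of $\cF$ at $V$ is its Laplacian $\Delta_V$. Put $R^2=|y|^2+|DV(y)|^2$. The operator $\mathcal A=\Delta_V-\frac12y\cdot D$ is self-adjoint on $L^2(e^{-R^2/4}d\mathrm{vol})$, with discrete spectrum. It has a basis of eigenfunctions, each the product of a harmonic function of degree $\gamma_j\geq0$ and a polynomial of degree $k$ in $R^2$. The eigenvalue is $-(\gamma_j+2k)/2$. Let $\mathcal E_N$ be the span of those with $\gamma_j+2k\leq N$, and let $\Pi$ be the projection onto it. The heat equation of the cone has a solution
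\[
\Phi_\ell=-J\,\big(|t|^\ell+c_1|t|^{\ell-1}R^2+\dots+c_\ell R^{2\ell}\big),\qquad t<0,
\]
and $\Phi_\ell(\cdot,-1)$ has the eigenvalue $-(\gamma+2\ell)/2$.

\begin{lem}\label{l-shoot}
Let $v$ solve \eqref{mod} on $B_3\times[-1,0]$, with $|v-V|\leq C\varrho^3$. Let $N\geq4$, and let either $\Phi=0$, or $\Phi=\Phi_\ell$ and $N=\gamma+2\ell$. For small $T$ there is $p\in\mathcal E_N$, tending to $0$ with $T$, such that the following holds. The solution $u$ of \eqref{mod}, on $\R^{26}$ or on a flat torus containing $B_3$, with
\[
u(x,-T)=\chi(x)\big(v(x,-T)+\Phi(x,-T)+T^{N/2}p(x/\sqrt T)\big)
\]
satisfies $|u-v|\leq C\varrho^N$ on $B_1\times[-T,0]$, with $C$ independent of $T$. Moreover $|t|^{-N/2}(u-v)(\sqrt{|t|}y,t)\to\Phi(y,-1)$ as $t\to0$, smoothly for $y\neq0$. If $v$ is odd and invariant, then on $\R^{26}$ we can take $u$ odd and invariant.
\end{lem}

\begin{proof}
For $p$ in the unit ball of $\mathcal E_N$ put $w=u-v$ and
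\[
m(t,p)=\sup_{B_1\times[-T,t]}|w|/\varrho^N .
\]
This is continuous for $t<0$. The function $w$ is bounded, and $(|x|^2+C(t+2T))^{N/2}$ is a Pucci supersolution. Hence $m(-T/2,p)\leq C$. Let $m_0$ be a large constant, to be fixed before $T$.

\noindent\textbf{The error term.} Put $\sigma=\frac1{16}$, $s=-\log|t|$ and $t_1=-T+T^{1+\sigma}$. Let $g(y,s)$ be $|t|^{-N/2}w(\sqrt{|t|}y,t)$, multiplied by a radial cutoff which is supported in $|t|^\sigma\leq|y|\leq|t|^{-\sigma}$ and equals $1$ for $2|t|^\sigma\leq|y|\leq\frac12|t|^{-\sigma}$. Suppose $t\geq t_1$ and $m(t,p)\leq2m_0$. Apply (R2) on cylinders of radius $\frac14|t|^{1/2+\sigma}$. On the support of $g$ we get
\[
|D^2(u-V)|+|D^2(v-V)|\leq C|t|^{1/2-5\sigma},\qquad|D^jw|\leq C|t|^{-j(1/2+\sigma)}\varrho^N .
\]
Therefore
\[
g_s=(\mathcal A+N/2)g+\mathbf e,\qquad\|\mathbf e\|_{L^2}\leq C(m_0)|t|^\sigma .
\]
Indeed, the nonlinear terms contribute $|t|^{1/2-7\sigma}$. The inner cutoff contributes $|t|^{-2\sigma}$ on a set of volume $C|t|^{26\sigma}$. The outer cutoff is negligible for the Gaussian weight. The rescaled initial values of $w$ are locally equicontinuous. So barriers at the initial time give $g(s_1)=\Phi(\cdot,-1)+p+o(1)$ in $L^2$ as $T\to0$, where $s_1=-\log|t_1|$.

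\noindent\textbf{The choice of $p$.} Multiply $\mathbf e$ by a continuous function of $m(t,p)$ which is $1$ on $[0,m_0]$ and $0$ beyond $2m_0$. The result $\hat{\mathbf e}$ is defined for all $s\geq s_1$ and is continuous in $p$. The map
\[
p\mapsto\Pi\big(g(s_1)-\Phi(\cdot,-1)\big)+\int_{s_1}^\infty e^{-(s-s_1)(\mathcal A+N/2)}\,\Pi\hat{\mathbf e}\,ds
\]
differs from the identity by $o(1)$. By Brouwer's theorem it has a zero $p=o(1)$. For this $p$, let $\hat g$ solve $\hat g_s=(\mathcal A+N/2)\hat g+\hat{\mathbf e}$ with $\hat g(s_1)=g(s_1)$. By Duhamel's formula, $\|\hat g-\Phi(\cdot,-1)\|_{L^2}$ is at most $1$ and tends to $0$.

\noindent\textbf{Estimate of $m$.} As long as $m\leq m_0$, we have $g=\hat g$. Fix a large $R_0$, depending only on $N$ and $\cF$. The local maximum principle gives $|w|\leq C|t|^{N/2}$ for $|x|\leq R_0\sqrt{|t|}$. For small $T$ the constant is independent of $m_0$, since the region removed by the inner cutoff has small volume. On $R_0\sqrt{|t|}\leq|x|\leq1$ we compare with the Pucci supersolution $|x|^N+\frac12R_0^2t|x|^{N-2}$. We obtain $m\leq C$, with $C$ independent of $m_0$. With $m_0=2C$ we conclude that $m\leq m_0$ and $g=\hat g$ for all times.

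In the symmetric case we use only the odd invariant part of $\mathcal E_N$.
\end{proof}

Fix $\ell\geq2$ and put $N=\gamma+2\ell$ and $q=\ell/(2-\gamma)>1$. Apply Lemma \ref{l-shoot} to $V$ and $\Phi_\ell$ on $\R^{26}$, and enlarge the solution by a parabolic dilation. We obtain an odd invariant solution $v$ on $B_3\times[-1,0]$ with
\begin{equation}\label{v}
|v-V|\leq c_0\varrho^N,
\end{equation}
where $c_0$ is as small as we wish. The profile of $v-V$ is a positive multiple of $\Phi_\ell$. Note that $v=0$ on $\partial\Omega$.

\subsection{Behavior near the vertex}

\begin{lem}\label{l-static}
We have $V-W=|x|^{\gamma-2+o(1)}V$ as $|x|\to\infty$. Every odd entire solution of $\cF(D^2u)=0$ with $0\leq u\leq V$ in $\Omega$ is one of the $W_\eps$, $0\leq\eps\leq\infty$.
\end{lem}

\begin{proof}
By the boundary Harnack inequality, $(V-W)/V$ is comparable to its maximum on each sphere. The normalized blow-downs of $V-W$ converge to positive harmonic functions of the cone in $\Omega$, which vanish on $\partial\Omega$ and are bounded near $0$. These are multiples of $J$. So $\mathfrak m(r)=\max_{|x|=r}(V-W)$ satisfies $\mathfrak m(2r)/\mathfrak m(r)\to2^\gamma$. This gives the first statement.

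Let $\eps_0$ be the largest $\eps$ with $u\leq W_\eps$ in $\Omega$. We may assume $\eps_0<\infty$. For $\eps>\eps_0$, the comparison principle gives a point of $\Omega$ on every large sphere where $u>W_\eps$. By the boundary Harnack inequality,
\[
W_{\eps_0}-u\leq C(W_{\eps_0}-W_\eps)
\]
in $\Omega$ on these spheres, with $C$ independent of $\eps$. Given $\eps_1>\eps_0$, the right side is at most $W_{\eps_0}-W_{\eps_1}$ if $\eps$ is close to $\eps_0$. For $\eps_0=0$ this follows from the growth of $\mathfrak m$. For $\eps_0>0$ it follows from the boundary Harnack inequality for the positive Jacobi field $x\cdot DW-2W$. Hence $u\geq W_{\eps_1}$ in $\Omega$, and we let $\eps_1\to\eps_0$.
\end{proof}

\begin{lem}\label{l-trap}
For small $\eta>0$ and any $P$ there is $k>0$ such that, for $t$ near $0$,
\[
W_{|t|^{q-\eta}}-|t|^P\leq v(\cdot,t)\leq W_{|t|^{q+\eta}}+|t|^P\qquad\text{in }\Omega\cap\{|x|\leq k\sqrt{|t|}\}.
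\]
\end{lem}

\begin{proof}
Given $P'\geq1$, the function
\begin{equation}\label{thin}
2|t|^{P'}-k^{-2}|x|^2|t|^{P'-1}
\end{equation}
is a Pucci supersolution on $|x|\leq k\sqrt{|t|}$, if $k$ is small. On $|x|=k\sqrt{|t|}$, the difference $V-v$ is comparable to $|t|^\ell J$, and hence to $|t|^{(q-1/2)(2-\gamma)}V$. By Lemma \ref{l-static}, for $t$ near $0$ we have there, in $\Omega$,
\[
W_{|t|^{q-\eta/2}}\leq v\leq W_{|t|^{q+\eta}} .
\]
Fix $t_*$ and put $b=(q-\eta)/(q-\eta/2)<1$. For $-|t_*|^b\leq t\leq t_*$, the solution $v$ thus lies between the stationary solutions $W_{|t_*|^{q-\eta}}$ and $W_{|t_*|^{q+\eta}}$ on the lateral boundary. All three vanish on $\partial\Omega$. By comparison with \eqref{thin}, the error at the time $t_*$ is at most $C|t_*|^{(1-b)P'}$. We take $P'$ large.
\end{proof}

The next lemma uses that blow-ups are stationary, an observation which also underlies \cite{NY}. For $t<0$ put $r(x,t)=\max\{|x|,|t|^{q+2\eta}\}$.

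\begin{lem}\label{l-reg}
Let $u$ solve \eqref{mod} near $(0,0)$ for $t\leq0$, with $|u-v|\leq C\varrho^{12q}$. Then in a neighborhood of $(0,0)$, for $t<0$, $u$ is smooth, $\|D^2u\|\leq K_0$, and $Du_t$ is bounded. Moreover $\sup_x|D^3u|=|t|^{-q+o(1)}$ there.
\end{lem}

\begin{proof}
Let $t_j\to0$ and $r_j\to0$, with $r_j\geq|t_j|^{q+2\eta}$. Consider
\[
u_j(y,s)=r_j^{-2}u(r_jy,t_j+r_j^2s),\qquad s\leq0 .
\]
The same rescalings of $v$ differ from $u_j$ by $o(1)$. If $r_j/\sqrt{|t_j|}$ is bounded below, they converge to $V$ by \eqref{v}. If this ratio tends to $0$, then by Lemma \ref{l-trap} they subconverge to an odd entire solution between $0$ and $V$ in $\Omega$. Since $v(0,t)=0$, (R1) gives $|v_t|\leq C|x|^{\alpha'}$ for some $\alpha'>0$. So the limit is stationary, and by Lemma \ref{l-static} it is some $W_\eps$. By Lemma \ref{l-trap}, it is $0$ if $r_j=|t_j|^{q+2\eta}$, and it is $V$ if $r_j\geq|t_j|^{q-2\eta}$.

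\noindent\textbf{Estimate of $D^2u$ and $D^3u$.} Take $r_j=r(x_j,t_j)$. Then the limit is smooth near $\lim x_j/r_j$. By (R2), $u$ is smooth near $(0,0)$ for $t<0$, with
\[
\|D^2u\|\leq\sup\|D^2W\|+1,\qquad|D^3u|\leq C/r(x,t),
\]
and it has uniform estimates of all orders at the scale $r(x,t)$. At the scale $|t|^{q-2\eta}$ the limit is $V$, whose Hessian is not constant. So $\sup_x|D^3u|\geq c|t|^{-q+2\eta}$. Since $\eta$ is arbitrary, the rate follows.

\noindent\textbf{Estimate of $Du_t$.} The above applies to $v$ as well. By the Schauder estimates, $|D(u-v)_t|\leq C\varrho^{12q}r(x,t)^{-3}\leq C$. So it suffices to treat $v$. For $|x|\geq k\sqrt{|t|}$, \eqref{v} and (R2) give $|v_t|\leq C|x|^{N-2}$ and $|Dv_t|\leq C|x|^{N-3}$. Comparison with \eqref{thin} then gives $|v_t|\leq C\varrho^{N-2}$ near $(0,0)$.

Put $Q_r=B_r\times(t-r^2,t]$, where $|t|^{q-2\eta}\leq r\leq\sqrt{|t|}$. Rescale $v_t$ on $Q_r$ and normalize its supremum to $1$. As $t\to0$ it subconverges to a bounded odd invariant solution of the heat equation of the cone. The lowest odd invariant mode is $J$. So by separation of variables, the limit is bounded by $C|y|^\gamma$ on the half cylinder. Hence there is $\lambda\in(0,1)$ with $\sup_{Q_{\lambda r}}|v_t|\leq\lambda^{\gamma-\eta}\sup_{Q_r}|v_t|$ for $t$ near $0$. Iterating, we find
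\[
\sup_{Q_r}|v_t|\leq C|t|^{\ell-1}r^{\gamma-\eta}.
\]
The Schauder estimate at the scale $r(x,t)$ now gives, for $|x|\leq k\sqrt{|t|}$,
\[
|Dv_t|\leq C|t|^{\ell-1-O(\eta)}r(x,t)^{\gamma-1}\leq C|t|^{\min\{\ell,q\}-1-O(\eta)},
\]
because $\ell+q(\gamma-1)=q$. This is bounded for small $\eta$.
\end{proof}

\subsection{The flow on the torus}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\mu$ so large that $\R^{26}/\mu\Lambda$ contains $B_3$. On this torus apply Lemma \ref{l-shoot} to $v$, with $\Phi=0$ and the order $12q$. Lemma \ref{l-reg} describes the resulting solution $u$ near $(0,0)$. We claim that, for small $T$, $u$ is smooth with $\|D^2u\|\leq K_0$ at all points with $-T/2\leq t\leq0$ and $|x|>\sqrt{|t|}$. Here $|x|$ is the distance to the origin.

For $|x|\leq T^{1/3}$ this follows from $|u-V|\leq C\varrho^4$ and (R2), used at the scale $\frac12\min\{|x|,\sqrt T\}$. Let $|x|\geq T^{1/3}$. Since $c_0$ and $p$ are small, the initial value has Hessian at most $K_0-1$ outside $B_{\sqrt T}$, and third derivatives $O(1/|x|)$ there. Inside $B_{\sqrt T}$ it differs from $V$ by $O(T^2)$. Rescale by $\sqrt T$ about $(x,-T)$ and subtract an affine function. As $T\to0$, the initial values have uniformly quadratic growth and subconverge to a quadratic polynomial. So the solutions converge to the corresponding polynomial solution, and (R2) proves the claim.

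Hence there is $t_0<0$ such that $u$ is smooth on the whole torus for $t_0\leq t<0$, with $\|D^2u\|\leq K_0$. In particular it solves \eqref{real}. The function $Du_t=D\Theta(D^2u)$ is bounded, and $\sup|D^3u|=|t|^{-q+o(1)}$. Define
\[
\varphi_t(z)=4\mu^{-2}u\big(\mu\Re z,\ t_0+\mu^2t/4\big),\qquad z\in\C^{26}/(\Lambda+i\Lambda'),
\]
and pull it back to $X$. Then $(F_{j\bar k})=(\varphi_{j\bar k})$ is $D^2u$, extended by zero. So $\varphi_t$ solves \eqref{flow} for $0\leq t<4|t_0|/\mu^2$, with the stated bounds and rate. Finally, $u$ and $D^2u$ are bounded independently of $\mu$ and $\ell$. Thus $\|\varphi_0\|_{C^1}\leq C/\mu$, which is as small as we wish.
\end{proof}

\end{document}
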